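\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
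\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\proofstep}[1]{\medskip\noindent\emph{#1.}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1.}\quad}
\numberwithin{equation}{section}

\title[Equidistribution on Drinfeld modular varieties]{Equidistribution of special points on products of Drinfeld modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the equidistribution form of the Andr\'e--Oort conjecture for an arbitrary product of Drinfeld modular varieties: Galois orbits of special points which escape all proper special subvarieties become equidistributed at $\infty$, at an almost polynomial rate. The number of factors, the ranks, the characteristic and the endomorphism orders are arbitrary. The CM fields may be inseparable, and no splitting condition is imposed. This strengthens the Andr\'e--Oort theorem for two Drinfeld modular curves in odd characteristic, recently reproved by Binyamini, Novikov and Saettone.
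\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\head{From density to equidistribution}
Binyamini, Novikov and Saettone \cite[Theorem~A, case~(H)]{bns} show by point counting that, for odd $q$, an irreducible curve in $Y(1)^2$ with infinitely many CM points is special. Equivalently, a sequence of CM points which meets each special curve finitely often is Zariski dense. Behind such a statement lies a stronger conjecture, that the Galois orbits of the points become equidistributed (see \cite{zhang} for Shimura varieties). For two modular curves it already contains the mixing conjecture of Michel and Venkatesh \cite{mv}. We prove the stronger conjecture for all products of Drinfeld modular varieties.

\head{Main results}
Let $F$ be a global function field of characteristic $p$ with constant field $\F_q$. Let $\infty$ be a place of $F$, and $A$ the ring of functions regular away from $\infty$. Fix $r_1,\dots,r_n\ge2$, and let $S$ be the product of the coarse moduli spaces of Drinfeld $A$-modules of these ranks.

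A point $y\in S(\C_\infty)$ is a tuple of homothety classes of $A$-lattices $\cL_i\subset\C_\infty$. Moving each lattice inside its $F_\infty$-span gives a map
\[
\prod_i\SL(F_\infty\cL_i)/\SL(\cL_i)\rightarrow S(\C_\infty).
\]
We write $m_y$ for the image of the invariant probability measure. It plays the part of the hyperbolic measure, and it depends on $y$ because $\SL_r(F_\infty)$ is not transitive on the Drinfeld period domain. A function $\phi\colon S(\C_\infty)\to\C$ has \emph{level $N>0$} if $\phi((u_i\cL_i)_i)=\phi((\cL_i)_i)$ whenever the $u_i\colon F_\infty\cL_i\to\C_\infty$ are $F_\infty$-linear and $|u_iz-z|\le q^{-N}|z|$ for all $z$.

A point $x=(\varphi_1,\dots,\varphi_n)$ is \emph{special} if each $\End(\varphi_i)$ has rank $r_i$ over $A$. Let $O(x)$ be its orbit under $\Aut(\overline F/F)$. Let $\Delta(x)$ be the least degree of an isogeny $\varphi_i\to\varphi_{i'}$, over all $i,i'$, where for $i=i'$ the elements of $A$ are excluded. Such isogenies define proper special subvarieties, so $\Delta(x)\to\infty$ is the natural condition for equidistribution.

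\begin{thmA}
There are constants $C$ and $\Delta_0$, depending only on $A$ and the ranks, with the following property. Let $x\in S(\C_\infty)$ be special with $\Delta=\Delta(x)\ge\Delta_0$, and put $\eta=\log\Delta/(\log\log\Delta)^C$. Then
\[
\Big|\frac1{\#O(x)}\sum_{y\in O(x)}\Big(\phi(y)-\int\phi\,dm_y\Big)\Big|\le e^{-\eta}
\]
for every $\phi$ of level $\eta$ with $|\phi|\le1$. For every bounded continuous $\phi$, the left side tends to $0$ as $\Delta(x)\to\infty$.
\end{thmA}

\begin{cor}\label{c:ao}
The function $\Delta$ is bounded on the special points of any nowhere dense closed subvariety of $S_{\C_\infty}$. In particular, case~{\rm(H)} of \cite[Theorem~A]{bns} holds for every $q$.
\end{cor}

Theorem~A follows from an adelic statement, which also covers sequences that stay inside a special subvariety. In Section~2 we attach a probability measure $\mu_{B,E}$ to a subalgebra $B$ of a product $M$ of matrix algebras and to a field $E$. It models the Galois orbit over $E$ of a special subvariety. Its logarithmic complexity is denoted by $d(B)$, and $R$ is a bound for $\dim_FM$ and $[E:F]$. Put $\kappa(d)=d/(\log d)^{2R+5}$.

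\begin{thmB}
Let $(B,E)$ be a normalized packet. Let $\delta$ be sufficiently large in terms of $F$, $\infty$ and $R$, and let $\fn$ be an effective divisor of degree at most $\kappa(\delta)$. There is an algebra $B\subseteq B^*\subseteq M$ with $d(B^*)<\delta$ such that
\[
|\mu_{B,E}(\Phi)-\mu_{B^*,E}(\Phi)|\le R\,e^{-\kappa(\delta)}
\]
for every $U(\fn)$-invariant function $\Phi$ on $[M]$ with $|\Phi|\le1$.
\end{thmB}

\head{Organization}
Section~2 introduces packets, estimates their volumes and heights, and relates them to CM Drinfeld modules. Section~3 proves an averaging statement and a statement on finite linear groups, combines them to enlarge a packet, and deduces the main results.

\head{Comparison with the Pila--Zannier strategy}
As in \cite{bns}, a large Galois orbit is played against a covering by few small sets. Here the small sets are congruence neighbourhoods at many auxiliary primes. Two conjugates in such a set stay close under all the isogenies built from those primes, and for most conjugates these isogenies sample the whole orbit. The orbit is therefore almost invariant under the relative position of the two conjugates at one further prime. This makes it almost invariant under a Hecke operator of a larger special subvariety, and a spectral gap finishes the argument.

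Obtaining invariance from two nearby generic points is a standard device of homogeneous dynamics, due to Ratner and made effective in \cite{emv}. Passing to larger special subvarieties through Hecke operators is the scheme of Edixhoven and Klingler--Yafaev, as used in \cite{hub}. Averages of simultaneous translations at many primes appear in Kim's work on the classical modular surface \cite{kim}. The expansion of class groups which we use is of the kind studied in \cite{jmv}.

\head{Earlier works}
Breuer \cite{breuer} proved Andr\'e--Oort for products of Drinfeld modular curves in odd characteristic, and the proof of \cite{bns} is extended to $Y(1)^n$ in \cite{bns2}. Hubschmid \cite{hub} treated one Drinfeld modular variety, for separable CM fields. These results concern Zariski closures. Equidistribution on a single Drinfeld modular curve is proved in \cite{sae}. For two factors, Shende--Tsimerman \cite{st} and Sawin \cite{sawin} proved mixing on the set of rank two bundles on $\mathbb P^1$, for maximal orders and large $q$. Over $\mathbb Q$, the mixing conjecture was proved conditionally in \cite{kha,bbk}, and \cite{kim} treats arbitrary imaginary quadratic orders. All these equidistribution results are in rank two.

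\head{Future directions}
We do not obtain a power saving. The auxiliary primes have degree about $\log d$ and must have total degree at most about $d$, which limits the number of isogenies in our averages. We also say nothing new about torsion points, that is, about case~(D) of \cite{bns}.

\head{Notation and conventions}
We write $\A$ for the adeles of $F$ and $W_\A=W\otimes_F\A$. For a place $v$, $o_v$ is the valuation ring of $F_v$ and $q_v$ the size of its residue field. We fix a uniformizer $\varpi$ at $\infty$, viewed as an idele. Effective divisors are identified with ideals of $\prod_vo_v$. Compact open $\prod_vo_v$-submodules of $W_\A$ are identified with vector bundles with generic fibre $W$. Implied constants depend only on $F$, $\infty$ and $R$.

\section{Packets}

\subsection{Admissible algebras}
Let $L_1,\dots,L_n$ be finite purely inseparable extensions of $F$, and let $V_i\neq0$ be a vector space over $L_i$. Put $M=\prod_i\End_{L_i}(V_i)$, and assume $\dim_FM\le R$. Fix vector bundles $\Lambda_i\subset V_{i,\A}$ on the curves of the $L_i$, and set
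\[
\cM=\prod_i\End(\Lambda_i)\subset M_\A,\qquad U=\cM^\times,\qquad U(\fn)=U\cap(1+\fn\cM).
\]
An $F$-subalgebra $B\subseteq M$ is \emph{admissible} if each $V_i$ is a simple $B$-module with commutative endomorphism ring. Then $B=\prod_jB_j$ with $B_j\simeq\Mat_{m_j}(F_j)$ for fields $F_j$. It acts on $V_i$ through a single factor $B_j$, and $\End_B(V_i)=F_j$.

Every algebra $B\subseteq B'\subseteq M$ is again admissible, and we write its factors as $B'_l\simeq\Mat_{m'_l}(F'_l)$. The map $B\to B'_l$ factors through one $B_j$, and $F'_l\subseteq F_j$.

Let $\cB=B_\A\cap\cM$, which is a product of orders $\cB_j$. Choose a maximal order $\cB^{\max}\supseteq\cB$, and let $g_j$ be the genus of $F_j$. Define
\[
d(B)=1+\sum_jg_j+\log_q[\cB^{\max}:\cB].
\]
By Riemann--Roch,
\begin{equation}\label{e:deg}
d(B)\asymp1+|\deg\cB|.
\end{equation}
Fix an effective divisor $\fc$ of degree $O(d(B))$ with $\fc\cB^{\max}\subseteq\cB$. We put $U_B(\fn)=\cB^\times\cap U(\fn)$ and
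\[
[B]=\prod_jB_j^\times\backslash B_{j,\A}^\times/\varpi^\Z,
\]
with invariant probability measure $\nu_B$. There are natural maps $[B]\to[B']\to[M]$, along which we pull back functions without comment. The determinant maps $[B]$ onto the compact group $\prod_j\A_{F_j}^\times/F_j^\times\varpi^{m_j\Z}$. Each fibre is an orbit of $\prod_j\SL_{m_j}(\A_{F_j})$ and has an invariant probability measure.

A \emph{packet} is a pair $(B,E)$, where $B$ is admissible and $E/F$ is an extension of degree at most $R$ with given embeddings $F_j\subseteq E$. The norms $N_{E/F_j}$ map $\A_E^\times$ onto a closed subgroup of the above compact group. Integrating the fibre measures against its Haar measure defines a probability measure $\mu_{B,E}$ on $[B]$. It is invariant under right translation by every $b$ with $\det b=(N_{E/F_j}e)_j$ for some $e\in\A_E^\times$.

The packet is \emph{normalized} if the fields $F_j$ with $m_j=1$ are distinct subfields of $E$, and $E$ is separable over each of them.

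Let $B\subseteq B'$, and let $\Phi'$ be the average of a function $\Phi$ along the fibres of the determinant of $[B']$. Transitivity of norms gives
\begin{equation}\label{e:up}
\mu_{B',E}(\Phi)=\mu_{B,E}(\Phi').
\end{equation}

\begin{lem}\label{l:field}
Let $(B,E)$ be a normalized packet and $\deg\fn\le d(B)$. There is a normalized packet $(B,E^\flat)$, with $E^\flat$ of genus $O(d(B))$, such that $\mu_{B,E^\flat}$ and $\mu_{B,E}$ agree on $U_B(\fn)$-invariant functions.
\end{lem}

\begin{proof}
The compositum $E_0\subseteq E$ of the $F_j$ has genus $O(d(B))$, by the Castelnuovo inequality. Let $W$ be the group of unit ideles of $E_0$ congruent to $1$ modulo $\fc\fn$, and let $E^\flat/E_0$ be the class field of $E_0^\times\cdot N_{E/E_0}\A_E^\times\cdot W$. This extension is abelian, of degree at most $[E:E_0]$, and its conductor divides $\fc\fn$. The genus bound follows. The norms of $W$ lie in $\det U_B(\fn)$, which gives the last assertion.
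\end{proof}

\subsection{Volumes and heights}
For $x\in M_\A^\times$, let $\hgt(x)$ be the least $t\ge1$ such that, for all $i$, the degree of every line subbundle of $x\Lambda_i$ exceeds the slope of $x\Lambda_i$ by at most $t$. We use reduction theory \cite{harder} in the following form: on a fixed curve, a bundle of bounded rank contains a direct sum of line bundles as a subsheaf of bounded colength.

It follows that $[M]$ has $O(t^{O(1)})$ orbits under $U$ of height at most $t$. It also follows that line subbundles of $x\cM x^{-1}$ have degree $O(\hgt x)$, and that $h^0(x\cM x^{-1})=O(\hgt x)$.

\begin{lem}\label{l:vol}
There is $c=c(F,\infty,R)>0$ such that, for a packet $(B,E)$ with $d=d(B)$, and for $b\in[B]$ and $t\geq 1$:
\begin{enumerate}
\item $\mu_{B,E}(b\,\cB^\times)\ll q^{-cd}$;
\item $\nu_B(b\,U_B(\fn))\ge q^{-O(d+\deg\fn+\hgt b)}$;
\item $\mu_{B,E}(\{\hgt>t\})\le q^{-t+O(d)}$.
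\end{enumerate}
\end{lem}

\begin{proof}
Normalize Haar measure so that $[B_j]$ has mass one. Let $h_j$ be the class number of $F_j$ and $k_j$ its constant field. By the mass formula \cite{weil}, the unit group of a maximal order has volume $\asymp h_j^{-1}|k_j|^{-(m_j^2-1)g_j}$. Moreover
\[
|k_j|^{g_j}/(g_j+1)\ll h_j\le(1+\sqrt{|k_j|})^{2g_j}.
\]
In a local order of rank at most $R$, the units have density at least $(1-1/q_v)^R$. So the index of $\cB_j^\times$ in the units of $\cB_j^{\max}$ is $[\cB_j^{\max}:\cB_j]$, up to a factor $q^{o(d)}$. Hence every $\cB_j^\times$ has volume at least $q^{-O(d)}$, and one of them has volume $O(q^{-cd})$.

The projection of $\mu_{B,E}$ to $[B_j]$ is at most $R\nu_{B_j}$, by the norm index inequality. This gives (1). The stabilizer of $b$ in $U_B(\fn)$ embeds in $H^0(b\cM b^{-1})$, which gives (2).

If $\hgt b>t$, then some twist $\mathcal E=b\Lambda_i(-N\infty)$ with $\chi(\mathcal E)\le-t+O(1)$ has a nonzero section. Here $N$ can be taken to depend only on $t$, $i$ and $\deg b\Lambda_i$. Let $B_j$ act on $V_i$. If $m_j\ge2$, Siegel's mean value formula \cite{weil} says that the number of nonzero sections has mean $q^{\chi(\mathcal E)}$ on each fibre of the determinant. If $m_j=1$, a nonzero section gives an injection $\cB_j\to\mathcal E$ of bundles of equal rank, so $t=O(d)$. This proves (3).
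\end{proof}

\subsection{Hecke operators}
Let $v$ be a place of $F$ at which $\cB_v$ is maximal, and identify $\cB_v$ with $\prod_j\prod_{v_j\mid v}\Mat_{m_j}(\cO_{v_j})$. Let $w\mid v$ be a place of $E$ of residue degree one, with uniformizer $\varpi_w$. Put
\[
a_w=\big(\diag(N_{E/F_j}\varpi_w,1,\dots,1)\big)_j\in B_v^\times,
\qquad
T_w\Phi(b)=\int_{\cB_v^\times}\Phi(bua_w)\,du,
\]
where $du$ has mass one. Translation by $a_w$ preserves $\mu_{B,E}$. Each $a_w\Lambda_i$ has colength one in $\Lambda_i$, so
\begin{equation}\label{e:bowen}
a_w^{-1}U(v)a_w\subseteq U.
\end{equation}
For the same reason, if $B\subseteq B'$ and $\cB'_v$ is also maximal, then $a_w$ represents the double coset defining the operator $T_w$ of $[B']$.

\begin{lem}\label{l:gap}
On the $\cB_v^\times$-invariant functions in $L^2(\nu_B)$ which are orthogonal to all functions of the determinant, $T_w$ has norm at most $3q_v^{-1/2}$.
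\end{lem}

\begin{proof}
Since $T_w$ is a tensor product of contractions, we may assume $B=\Mat_m(F_1)$ with $m\ge2$. For $m=2$ the claim follows from Drinfeld's theorem \cite{dr2} that the local components of unitary cuspidal representations are tempered, since those of unitary Eisenstein series are tempered too.

Let $m\ge3$, let $\mathbf k$ be the completion of $F_1$ below $w$, and restrict to $\GL_2(\mathbf k)\ltimes\mathbf k^2$. By strong approximation and the Howe--Moore theorem \cite{hm}, $\mathbf k^2$ fixes no nonzero vector in the orthogonal complement. So the spectral measure of a $\cB_v^\times$-invariant unit vector lives on $\mathbf k^2-\{0\}$, and it is invariant under the maximal compact subgroup of $\GL_2(\mathbf k)$. It gives mass $1-2/(q_v+1)$ to the set $\{|x_1|=|x_2|\}$, which is disjoint from its translate by $a_w$. By Cauchy--Schwarz, $|\langle a_w\xi,\xi'\rangle|\le2\sqrt{2/(q_v+1)}$ for any two such vectors.
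\end{proof}

\subsection{CM Drinfeld modules}\label{s:cm}
Let $G=\prod_i\GL_{r_i}$. Let $\cZ$ be the set of tuples of $F_\infty$-linear maps $z_i\colon F_\infty^{r_i}\to\C_\infty$ with two properties: the images of the standard basis vectors are roots of monic polynomials of degree $r_i$ over $o_\infty$, and $|z_i(a)|\ge|\varpi|$ for all primitive $a\in o_\infty^{r_i}$. By continuity of roots, $\cZ$ is compact.

For $z\in\cZ$ and $g\in G(\A)$, let $P(z,g)\in S(\C_\infty)$ be the point with lattices
\[
z_i\,g_{i,\infty}^{-1}\big(F^{r_i}\cap g_{i,f}\widehat A^{r_i}\big).
\]
The map $P$ is continuous and factors through $G(F)\backslash G(\A)/(\varpi^\Z)^n$. By strong approximation, $m_{P(z,g)}$ is the image under $P(z,\cdot)$ of the invariant measure on the fibre of the determinant through $g$.

Let $x$ be special. Its lattices can be taken inside its CM fields $K_i\subset\C_\infty$, each of which has a single place above $\infty$. Let $\Lambda_i\subset\A_{K_i}$ be the product of the completion of the $i$th lattice with the valuation ring of $K_{i,\infty}$. Identify $K_i$ with $F^{r_i}$, and choose $g_0\in G(\A)$ carrying the standard adelic lattices to the $\Lambda_i$. Composing $g_{0,\infty}$ with the inclusions $K_{i,\infty}\subset\C_\infty$ gives $z\in\cZ$ with $x=P(z,g_0)$.

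Let $E$ be the normal closure of $K_1\cdots K_n$ over $F$. By Drinfeld's reciprocity law in rank one \cite[\S8]{dr1}, applied to each $K_i$, the Artin symbol of $e\in\A_E^\times$ sends $x$ to $P(z,(N_{E/K_i}e)_i\,g_0)$, for the appropriate sign convention (see also \cite{hub}).

We now normalize. Let $K_i'=K_i^{1/p^{a_i}}$ be the largest purely inseparable extension of $K_i$ in $E$, so that $E/K_i'$ is separable. The norm from $K'_i$ to $K_i$ is the isomorphism $y\mapsto y^{p^{a_i}}$, and it carries $L_i=F^{1/p^{a_i}}$ onto $F$. Take $V_i=K_i'$, transport $\Lambda_i$ along this isomorphism, and thereby identify $M_\A^\times$ with $G(\A)$. Let $B_x\subset M$ be the product of the \emph{distinct} fields among the $K'_i$, acting by multiplication. Then $(B_x,E)$ is a normalized packet, and $R$ is bounded in terms of the ranks.

\begin{lem}\label{l:dict}
Let $\phi$ be bounded and continuous, and put $\Phi(g)=\phi(P(z,gg_0))$.
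\begin{enumerate}
\item The averages of $\phi(y)$ and of $\int\phi\,dm_y$ over the orbit of $x$ under $\Aut(\overline F/E)$ are $\mu_{B_x,E}(\Phi)$ and $\mu_{M,E}(\Phi)$, respectively.
\item If $\phi$ has integral level $N$, then $\Phi$ is invariant under $U((N+1)\infty)$.
\item If $B_x\subseteq B\subsetneq M$, then $\log\Delta(x)\ll d(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the reciprocity law together with \eqref{e:up}. For (2), an element $u$ of that group satisfies $|uy-y|\le|\varpi|^N|y|$ on each $K_{i,\infty}$.

For (3), choose $0\ne a\in A$ of degree $O(d(B))$ divisible by the finite part of $\fc$. Suppose first that $F_j=\End_B(V_i)$ is larger than $L_i$ for some $i$. We have $F_j\subseteq K_i'$. By Riemann--Roch there is $\alpha\in F_j-L_i$, integral over $A$, of degree $O(d(B))$. Then $a\alpha$ gives an endomorphism of $\varphi_i$ outside $A$, of degree $q^{O(d(B))}$.

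Otherwise, since $B\ne M$, there is an isomorphism of $B$-modules $V_i\to V_{i'}$ with $i\ne i'$, and $L_i=F_j=L_{i'}$. It is $B_x$-linear, so $K'_i=K'_{i'}$ and it is a homothety. It maps $\cB^{\max}\Lambda_i$ onto a multiple of $\cB^{\max}\Lambda_{i'}$ by an idele of $L_i$. After scaling by $L_i^\times$, the finite part of this idele is integral and of bounded degree. Multiplying by $a$ gives an isogeny $\varphi_i\to\varphi_{i'}$ of degree $q^{O(d(B))}$.
\end{proof}

\section{The invariance strategy}

In Sections~3.1--3.3, $(B,E)$ is a normalized packet, $d=d(B)$ is sufficiently large, $\deg\fn\le\kappa(d)$, and $E$ has genus $O(d)$. We write $\mu=\mu_{B,E}$.

Call a place of $F$ \emph{split} if it splits completely in the Galois closure of the maximal separable subextension of $E/F$. This closure has genus $O(d)$. By Weil's theorem there is an integer $n_0=O(\log d)$, with $q^{n_0}\ge d^{10}$, such that at least $d^2$ places of degree $n_0$ are split (see \cite[Chapter~9]{rosen}).

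\subsection{Averaging along isogenies}

\begin{prop}\label{p:avg}
Let $\cF$ be a finite family of functions on $[B]$, bounded by $1$, each invariant under $U_B(\fn v)$ for some place $v$ of degree $n_0$. Let $1\le s\le d$. There are places $w_1,\dots,w_s$ of $E$ of residue degree one, above distinct places $v_1,\dots,v_s\nmid\fc\fn$ with $n_0<\deg v_i\ll\log d$, such that the averages
\[
\cA\Psi(b)=2^{-s}\sum_{I\subseteq\{1,\dots,s\}}\Psi(ba_I),\qquad a_I=\prod_{i\in I}a_{w_i},
\]
satisfy
\[
\sum_{\Psi\in\cF}\|\cA\Psi-\mu(\Psi)\|^2_{L^2(\mu)}\le2\,(3/4)^s\,\#\cF.
\]
\end{prop}

\begin{proof}
Choose a random place $w$ as follows. Pick an integer $t$ uniformly in $(n_0,2n_0]$, and then a uniform place of $E$ of degree $t$ over the constant field of $E$. Condition on $w$ having residue degree one over $F$ and not dividing $\fc\fn$. This event has probability $1-o(1)$.

Fix $\Psi\in\cF$, invariant under $U_B(\fn v)$. On functions with this invariance, $\mu$ agrees with the normalized restriction of $\nu_B$ to the inverse image of an open subgroup under the determinant. On the resulting Hilbert space, the operators
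\[
Q_w=\tfrac14(2+T_w+T_w^*)
\]
are positive and commute. We claim that $\mathbb E\,Q_w$ has norm at most $3/4$ on the functions of mean zero.

By Lemma~\ref{l:gap}, it suffices to consider a nontrivial character of that open subgroup. Its eigenvalue under $T_w$ is $\chi(\varpi_w)$, for a nontrivial Hecke character $\chi$ of $E$. The conductor of $\chi$ divides $\fc\fn v$, and $\chi(\varpi^{R!})=1$. If $\chi$ is nontrivial on ideles of degree zero, Weil's Riemann hypothesis shows that its mean over the places of degree $t$ is $O(dtq^{-t/2})=o(1)$. Otherwise $\chi(\varpi_w)=\zeta^t$ for a root of unity $\zeta\ne1$ of bounded order, and the mean over $t$ is $o(1)$. This proves the claim.

Choose $w_1,\dots,w_s$ independently, and put $\Psi_0=\Psi-\mu(\Psi)$. The quantity $\langle Q_{w_1}\cdots Q_{w_s}\Psi_0,\Psi_0\rangle$ is nonnegative, with expectation at most $(3/4)^s$. If the $v_i$ are distinct, it equals $\|\cA\Psi_0\|^2$. To see this, expand the square and use the invariance of $\mu$ under the $a_{w_i}$ and under the elements of determinant one in the $\cB_{v_i}^\times$. The $v_i$ are distinct with probability at least $1/2$. Summing over $\cF$, we conclude.
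\end{proof}

\subsection{Generation modulo a split place}
Let $B\subseteq B'\subseteq M$. Let $v$ be a split place of degree $n_0$ at which $\cB_v$ and $\cB'_v$ are maximal, and let $k$ be its residue field. Above $v$, all completions of subfields of $E$ are purely inseparable over $F_v$, with residue field $k$. For a place $w'\mid v$ of $E$, put
\[
D_{w'}=\big\{(\diag(N_{E/F_j}y,1,\dots,1))_j:y\in\cO_{w'}^\times\big\}\subset\cB_v^\times.
\]
The local norm here is the isomorphism $y\mapsto y^{e_j}$, where $e_j$ is the inseparable degree of $E/F_j$. Let $H_v$ be generated by all the $D_{w'}$ and $\SL_{m_j}(\cO_{v_j})$. It preserves $\mu$, and it surjects onto each $\cB_{j,v}^\times$.

Fix $w\mid v$. Let $v'_l$ be the place of $F'_l$ below $w$, and let $W_l=k^{m'_l}$ be the corresponding simple $\cB'_v$-module. Suppose that $B$ acts on it through $B_j$, and that $F_j/F'_l$ has inseparable degree $f_l$. Then
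\begin{equation}\label{e:W}
W_l\simeq\bigoplus_{v_j\mid v'_l}\big(\cO_{v_j}/\varpi_{v_j}^{f_l}\big)^{m_j}
\end{equation}
as a $\cB_v$-module.

\begin{prop}\label{p:trans}
Let $H_v\subseteq\cH\subseteq\cB_v'^\times$ be a group such that the $\cH$-conjugates of $\cB_v$ generate the $o_v$-algebra $\cB'_v$. Then $\cH$ is transitive on tuples of hyperplanes, one in each $W_l$.
\end{prop}

A \emph{root subgroup} of $\GL(W)$ is a group $1+kN$, with $N$ nilpotent of rank one. Since $k$ is large, we may use the following facts.
\begin{itemize}
\item[(a)] A subgroup of $\GL_m(k)$ containing the diagonal torus is monomial or contains a root subgroup \cite{bor}.
\item[(b)] An irreducible subgroup of $\GL(W)$ generated by root subgroups is $\SL(W)$ or $\Sp(W)$ \cite{mcl}.
\item[(c)] An isomorphism $\PSL(W_1)\to\PSL(W_2)$ is induced by a semilinear bijection $W_1\to W_2$, or, in dimension at least $3$, by one $W_1^*\to W_2$ \cite{dieu}.
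\end{itemize}

\begin{proof}
We may discard the $W_l$ of dimension one.

\proofstep{One factor}
Let $W=W_l$ have dimension $m\ge2$. We show that the image $\overline\cH$ of $\cH$ in $\GL(W)$ contains $\SL(W)$.

A subgroup of index at most $m!$ in the unit group of a subalgebra of $\End(W)$ has more elements than any proper subspace of that subalgebra, so it spans the subalgebra. By hypothesis, it follows that every subgroup of index at most $m!$ in $\overline\cH$ is absolutely irreducible.

The diagonal matrices of $\cB_v$ act on \eqref{e:W} through an algebra $\cR$ of dimension $m$. It is a product of copies of $k[\epsilon]/\epsilon^{f_l}$, it is generated by one element, and $\cR^\times\subseteq\overline\cH$. If $f_l>1$, then $\cR^\times$ contains a root subgroup. If $f_l=1$, then $\overline\cH$ contains one by (a).

Let $\cH_0$ be the normal subgroup generated by all root subgroups of $\overline\cH$. The stabilizer of an $\cH_0$-isotypic component of $W$ has index at most $m$, so $W$ is isotypic. As $\cH_0$ contains a transvection, $W$ is irreducible under $\cH_0$.

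By (b), either $\cH_0=\SL(W)$, or $\overline\cH$ consists of symplectic similitudes. In the second case, let $y$ generate $\cR$ and let $y^*$ be its adjoint. Then $(y^*+c)(y+c)$ is scalar for at least two $c\in k$. So $y+y^*$ and $y^*y$ are scalar, and $y$ satisfies a quadratic equation. Thus $m=2$, and again $\cH_0=\SL(W)$.

\proofstep{Two linked factors}
It suffices to show that the commutator subgroup of $\cH$ surjects onto $\prod_l\PSL(W_l)$. These groups are simple and nonabelian. If surjectivity fails, Goursat's lemma gives two indices, say $1$ and $2$, for which the image is the graph of an isomorphism. The group $\cH$ normalizes this graph. By (c), and since $\PSL$ has trivial centralizer in $\PGL$, there is a character $\lambda\colon\cH\to k^\times$ with
\begin{equation}\label{e:link}
h\circ\psi=\lambda(h)\,\psi\circ h\qquad(h\in\cH).
\end{equation}
Here $\psi\colon W_1^{\theta}\to W_2$ is a $\sigma$-semilinear bijection, with $\sigma\in\Aut(k)$ and $\theta=\pm1$. We write $W_1^{1}=W_1$ and $W_1^{-1}=W_1^*$, and we take $\theta=1$ if the common dimension $m$ is $2$.

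Let $B$ act on $W_1$ and $W_2$ through $B_{j_1}$ and $B_{j_2}$. If $m_{j_1}\ge2$, the special linear group of $\cB_{j_1,v}$ acts non-scalarly on $W_1$, hence on $W_2$, so $j_1=j_2$. The same holds if $m_{j_2}\ge2$. Otherwise $e_{j_1}=e_{j_2}=1$, because the packet is normalized. Thus $e_{j_1}=e_{j_2}$ in all cases.

\proofstep{Removing the twists}
We show that $\theta=1$, $\sigma=\mathrm{id}$ and $\lambda|_{H_v}=1$. By \eqref{e:W}, $D_{w'}$ acts non-scalarly on $W_l$ if $w'\mid v_l'$, and trivially otherwise. So $w'\mid v'_1$ if and only if $w'\mid v_2'$, and $\lambda$ is trivial on $D_{w'}$ for all other $w'$.

Let $w'\mid v_1'$. Since $e_{j_1}=e_{j_2}$, we can identify $D_{w'}$ with $k[[\epsilon]]^\times$ so that, for $l=1,2$,
\[
W_l=k[\epsilon]/\epsilon^{f_l}\oplus W_l^0,
\]
with action by multiplication on the first summand and trivial action on the second. The module $W_1^\theta$ has the same shape, with $y$ acting by $y^\theta$. The character $\lambda$ is trivial on the pro-$p$ group $1+\epsilon k[[\epsilon]]$. Comparing the ranks of $h-1$ for $h=1+\epsilon$ gives $f_1=f_2$, which we call $f$.

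Suppose $f=1$, and compare the eigencharacters of $c\in k^\times$ in \eqref{e:link}. Either $\lambda(c)=1$ and $\sigma(c)^\theta=c$ for all $c$, or $m=2$ and $\sigma(c)=c^{-1}$ for all $c$. Inversion is not a field automorphism. So the first case holds, with $\theta=1$ and $\sigma=\mathrm{id}$.

Suppose $f\ge2$, and let $\epsilon$ act by $0$ on $W_l^0$. Taking $h=1+c\epsilon^{f-1}$ gives $c\,\epsilon^{f-1}\psi=\theta\sigma(c)\,\psi\epsilon^{f-1}$ for all $c\in k$. So $\sigma=\mathrm{id}$, and $\psi$ matches the images of $\epsilon^{f-1}$. The action of $k^\times$ on these lines gives $\lambda(c)=c^{1-\theta}$. If $\theta=-1$, then $W_1^0=0$, since $c^2$ is not an eigencharacter on $W_2$. Hence $f=m\ge3$. But then $(1+c\epsilon)^{-1}=\psi^{-1}(1+c\epsilon)\psi$ is affine in $c$, which contradicts $\epsilon^2\ne0$. So $\theta=1$.

In both cases $\lambda$ is trivial on $D_{w'}$. The groups $\SL_{m_j}(\cO_{v_j})$ are perfect, so $\lambda|_{H_v}=1$.

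\proofstep{The contradiction}
Suppose that $m_{j_1}=m_{j_2}=1$. For $h\in k^\times\subset D_{w'}$ with $h\neq1$, the image of $h-1$ on $W_l$ is the summand of \eqref{e:W} at the place below $w'$, or zero if there is none. Hence $w'$ and $w$ agree on $F_{j_1}$ if and only if they agree on $F_{j_2}$. Since $v$ is split, places above $v$ correspond to embeddings into $\overline{F_v}$. Counting them gives $[E:F_{j_1}]=[E:F_{j_1}F_{j_2}]=[E:F_{j_2}]$. So $F_{j_1}=F_{j_2}$, and $j_1=j_2$ by normalization.

Thus $j_1=j_2$ in every case. As $H_v$ surjects onto $\cB_{j_1,v}^\times$, the map $\psi$ is $\cB_v$-linear. By \eqref{e:link}, it then commutes with all $\cH$-conjugates of $\cB_v$, and so with $\cB'_v$. This is impossible, because $W_1$ and $W_2$ belong to different factors of $\cB'_v$.
\end{proof}

\subsection{Enlarging a packet}
By Lemma~\ref{l:vol}(3), there is $c_0=O(1)$ with $\mu(\{\hgt\le c_0d\})\ge1/2$. A \emph{cell} is a measurable set $\cC\subset[B]$ of points of height at most $c_0d$, together with measurable choices of representatives $b\in B_\A^\times$ and of elements $\gamma_b\in M^\times$, such that all the $\gamma_bb$ lie in one coset $xU$. Measurable subsets of cells are cells.

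The points of height at most $c_0d$ mapping to a given $U$-orbit in $[M]$ form a cell. Indeed, two of them satisfy $\gamma b\in b_1U\cdot(\varpi^{n_i})_i$. By degrees of determinants, $n_i$ depends only on the factor of $B$ acting on $V_i$, so the powers of $\varpi$ can be absorbed in $b$. In particular, there is a cell of measure at least $d^{-O(1)}$.

Let $B(\cC)$ be the smallest subalgebra of $M$ which contains $B$ and is normalized by all $\gamma_b^{-1}\gamma_{b'}$ with $b,b'\in\cC$.

\begin{lem}\label{l:normalizer}
A cell $\cC$ is a union of $O(1)$ subcells, on each of which all $\gamma_b^{-1}\gamma_{b'}$ lie in $B(\cC)^\times$.
\end{lem}

\begin{proof}
Put $B'=B(\cC)$. Its centre has $O(1)$ automorphisms over $F$. After subdividing, we may assume that all $\gamma_b^{-1}\gamma_{b'}$ act trivially on it. Fix $b_1$. By Skolem--Noether, $\gamma_{b_1}^{-1}\gamma_b=z\gamma'$, with $\gamma'\in B'^\times$ and $z=(z_i)$, where $z_i\in\End_{B'}(V_i)^\times$.

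We have $z\beta\in U$ for $\beta=b_1^{-1}\gamma'b\in B_\A'^\times$. So, if $B'_l$ acts on $V_i$, then $z_i^{m'_l}\det\beta_l$ is a unit idele of $F'_l$. If $B'_l$ also acts on $V_{i'}$, then $z_i/z_{i'}$ is a unit at every place, hence a constant. This leaves $O(1)$ possibilities for the coset $zB'^\times$.
\end{proof}

\begin{lem}\label{l:spread}
Let $\cC$ be a cell, $b_0\in\cC$ and $B'=B(\cC)$. Put $u_b=b_0^{-1}\gamma_{b_0}^{-1}\gamma_bb\in U$. Then $d(B')=O(d)$. For all $v$ outside a set of total degree $O(d)$, the $o_v$-algebra $\cB'_v$ is generated by the conjugates of $\cB_v$ under the group generated by the $u_{b,v}$.
\end{lem}

\begin{proof}
Suppose that both assertions hold for an algebra $B\subseteq B^1\subsetneq B'$. They hold for $B^1=B$. Some $\gamma=\gamma_{b_0}^{-1}\gamma_b=b_0u_bb^{-1}$ does not normalize $B^1$. Let $B^2\subseteq B'$ be generated by $B^1$ and $\gamma B^1\gamma^{-1}$.

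Since $b_0$ and $b$ lie in $B^1_\A$, the subbundles of $b_0\cM b_0^{-1}$ with generic fibres $B^1$, $\gamma B^1\gamma^{-1}$ and $B^2$ are
\[
b_0\cB^1b_0^{-1},\qquad b_0u_b\cB^1u_b^{-1}b_0^{-1}=\gamma b\cB^1b^{-1}\gamma^{-1},\qquad b_0\cB^2b_0^{-1}.
\]
The first two have degree $\deg\cB^1=O(d)$, by \eqref{e:deg}. Their line subbundles have degree at most $O(d)$, because $\hgt b_0\le c_0d$. By reduction theory, each of them is therefore generically spanned by line bundles of degree at least $-O(d)$.

Products of at most $R$ such line bundles span $B^2$ generically. Selecting a basis, we find a subsheaf of $b_0\cB^2b_0^{-1}$ of full rank and of degree at least $-O(d)$, contained in the ring generated by the first two bundles. The degree of $b_0\cB^2b_0^{-1}$ is at most $O(d)$. So this subsheaf has colength $O(d)$, and $d(B^2)=O(d)$ by \eqref{e:deg}. Both assertions thus hold for $B^2$. We reach $B'$ in at most $R$ steps.
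\end{proof}

\begin{prop}\label{p:step}
There is an algebra $B\subsetneq B'\subseteq M$, generated by $B'^\times$-conjugates of $B$, such that
\[
|\mu_{B,E}(\Phi)-\mu_{B',E}(\Phi)|\le e^{-\kappa(d)}
\]
for every $U(\fn)$-invariant $\Phi$ on $[M]$ with $|\Phi|\le1$.
\end{prop}

\begin{proof}
\emph{A minimal cell.}
For $0\le i\le R+1$, put $\ell_i=d(\log d)^{2i-2R-4}$. Consider the least dimension of $B(\cC)$ among cells of measure at least $e^{-\ell_i}$. It lies between $1$ and $R$ and does not increase with $i$, so it takes the same value at two consecutive indices. We thus find a number $\ell$ with
\[
\kappa(d)\log d\le\ell\le d/(\log d)^4,
\]
and a cell $\cC$ with $\mu(\cC)\ge e^{-\ell}$, such that
\begin{equation}\label{e:minimal}
B(\cC')=B(\cC)\quad\text{whenever }\cC'\subseteq\cC\text{ and }\mu(\cC')\ge e^{-\ell(\log d)^2}.
\end{equation}
Put $B'=B(\cC)$.

\proofstep{The test functions}
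Consider the places $w$ of $E$ above split places $v\nmid\fc\fn$ of degree $n_0$ at which $\cB'_v$ is maximal. Let $T'_w$ be the Hecke operator of $[B']$. For $0\le t\le d^3$ and $u\in\cB_v'^\times$, define a function on $[B']$ by
\[
\Psi_{w,t,u}(b)=(T_w'^{\,t}\Phi)(bua_w).
\]
It is bounded by $1$ and invariant under $U_{B'}(\fn v)$. It depends on $u$ only through the tuple of hyperplanes $ua_wW_l\subset W_l$. So these functions form a family $\cF$ of size $d^{O(1)}$.

Apply Proposition~\ref{p:avg} with $s=\lceil20\ell\rceil$. Since $(3/4)^s\le e^{-5\ell}$, Chebyshev's inequality shows that
\begin{equation}\label{e:generic}
|\cA\Psi(b)-\mu(\Psi)|\le e^{-\ell}\qquad\text{for all }\Psi\in\cF,
\end{equation}
for all $b$ outside a set of measure at most $e^{-2\ell}$.

\proofstep{The pigeonhole principle}
Remove this set from $\cC$, and put $\fp=v_1\cdots v_s$. Subdivide the remainder according to Lemma~\ref{l:normalizer}, and according to the class of $x^{-1}\gamma_bb$ in $U/U(\fn\fp)$. There are $e^{O(\ell\log d)}$ pieces. So one piece $\cC'$ has measure at least $e^{-\ell(\log d)^2}$, and $B(\cC')=B'$ by \eqref{e:minimal}.

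Fix $b_0\in\cC'$. For every $b\in\cC'$ we have
\begin{equation}\label{e:close}
\gamma_{b_0}^{-1}\gamma_b\,b=b_0u_b,\qquad\gamma_{b_0}^{-1}\gamma_b\in B'^\times,\qquad u_b\in U_{B'}(\fn\fp).
\end{equation}
In particular, $B'$ is generated by $B'^\times$-conjugates of $B$. If $B'=B$, then $\cC'\subseteq b_0\cB^\times$. This contradicts Lemma~\ref{l:vol}(1), since $\ell(\log d)^2=o(d)$. Hence $B'\ne B$.

\proofstep{Extra invariance}
Apply Lemma~\ref{l:spread} to $\cC'$. It gives $d(B')=O(d)$. Among the $d^2$ split places of degree $n_0$, we can therefore choose $v\nmid\fc\fn$ such that $\cB'_v$ is maximal and $v$ is not exceptional in that lemma. Fix $w\mid v$ and $t\le d^3$, and put $\rho(u)=\mu(\Psi_{w,t,u})$. Then $\rho(hu)=\rho(u)$ for $h\in H_v$.

Let $b\in\cC'$. By \eqref{e:bowen} and \eqref{e:close}, the element $a_I^{-1}u_ba_I$ lies in $U_{B'}(\fn)$, and its component at $v$ is $u_{b,v}$. Hence
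\[
\Psi_{w,t,u}(ba_I)=\Psi_{w,t,u}(b_0u_ba_I)=\Psi_{w,t,u_{b,v}u}(b_0a_I)
\]
for every $I$. Average over $I$, and use \eqref{e:generic} at both $b$ and $b_0$. This gives
\[
|\rho(u_{b,v}u)-\rho(u)|\le2e^{-\ell}\qquad\text{for all }u\in\cB_v'^\times.
\]

By Proposition~\ref{p:trans}, the group generated by $H_v$ and the $u_{b,v}$ is transitive on the tuples of hyperplanes. There are $d^{O(1)}$ tuples, so any two are joined by a path of length $d^{O(1)}$ in these generators and their inverses. Thus $\rho$ varies by at most $d^{O(1)}e^{-\ell}$.

Now $\rho(1)=\mu(T_w'^{\,t}\Phi)$, because $a_w$ preserves $\mu$, and the mean of $\rho$ is $\mu(T_w'^{\,t+1}\Phi)$. Summing over $t<t_0=\lfloor d^3\rfloor$, we obtain
\begin{equation}\label{e:stationary}
|\mu(\Phi)-\mu(T_w'^{\,t_0}\Phi)|\le d^{O(1)}e^{-\ell}.
\end{equation}

\proofstep{The spectral gap}
Let $\Phi'$ be as in \eqref{e:up}. It is a function of the determinant, so $T'_w$ acts on it as translation by $a_w$. Hence $\mu(T_w'^{\,t_0}\Phi')=\mu(\Phi')=\mu_{B',E}(\Phi)$.

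The function $\Xi=T_w'^{\,t_0}(\Phi-\Phi')$ is bounded by $2$ and invariant under $U_{B'}(\fn)$. By Lemma~\ref{l:gap}, its norm in $L^2(\nu_{B'})$ is at most $2^{-t_0}$. By Lemma~\ref{l:vol}(2) for $B'$, we get $|\Xi(b)|\le2^{-t_0}q^{O(d^2)}$ whenever $\hgt b\le d^2$. By Lemma~\ref{l:vol}(3), the remaining points have $\mu$-measure at most $q^{-d^2+O(d)}$. So $|\mu(\Xi)|\le e^{-d}$. Together with \eqref{e:stationary} and $\ell\ge\kappa(d)\log d$, this proves the proposition.
\end{proof}

\subsection{Equidistribution and Andr\'e--Oort}

\begin{proof}[Proof of Theorem~B]
If $d(B)<\delta$, take $B^*=B$. Otherwise $\kappa(d(B))\ge\kappa(\delta)$, and we apply Proposition~\ref{p:step} to the packet $(B,E^\flat)$ of Lemma~\ref{l:field}. Both $\Phi$ and $\Phi'$ are $U_B(\fn)$-invariant, so by \eqref{e:up} the resulting inequality also holds for $E$.

Since $B'$ is generated by $B'^\times$-conjugates of $B$, the algebra $B$ surjects onto the product of the commutative factors of $B'$. These are therefore distinct commutative factors of $B$, and $(B',E)$ is normalized. We repeat the argument with $B'$. The dimension increases at each step, so the process stops after at most $R$ steps.
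\end{proof}

\begin{proof}[Proof of Theorem~A]
All points of $O(x)$ have the same $\Delta$ and the same field $E$, and $O(x)$ is a union of orbits over $E$. It suffices to treat one of these, say that of $x$.

Apply Theorem~B to $(B_x,E)$ with $\delta=c_1\log\Delta$. If $c_1>0$ is small enough, Lemma~\ref{l:dict}(3) forces $B^*=M$. Take $C=2R+6$, so that $\eta=o(\kappa(\delta))$. The first assertion now follows from Lemma~\ref{l:dict}(1) and (2).

Let $\phi$ be continuous with $|\phi|\le1$, and let $\varepsilon>0$. We have $d(M)=O(1)$. By Lemma~\ref{l:vol}(3), there is $t$, independent of $x$, such that $\{\hgt>t\}$ has $\mu_{M,E}$-measure at most $\varepsilon$. By Theorem~B, its $\mu_{B_x,E}$-measure is at most $2\varepsilon$ for large $\Delta$.

Since $\cZ$ is compact, the functions $\phi(P(z,\cdot))$ are equicontinuous on compact sets. So, on $\{\hgt\le t\}$, the function $\Phi$ is within $\varepsilon$ of a $U(N\infty)$-invariant function bounded by $1$, with $N$ independent of $x$. Applying Theorem~B to that function, we see that the left side in Theorem~A is $O(\varepsilon)$ for large $\Delta$.
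\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ao}]
Suppose that special points $x_k$ with $\Delta(x_k)\to\infty$ lie on a nowhere dense closed subvariety. They are algebraic over $F$. So all the orbits $O(x_k)$ lie on one nowhere dense closed subvariety $V$, the union of the finitely many conjugates of their Zariski closure.

By Section~\ref{s:cm}, the measures $m_{P(z,g)}$ depend continuously on $(z,\det g)$, which ranges over a compact space. Along a subsequence, the averages of the $m_y$ over $O(x_k)$ therefore converge weakly to a probability measure $m$ which is a mixture of such measures. By Theorem~A, the uniform measures on the $O(x_k)$ also converge to $m$. Since $V(\C_\infty)$ is closed, $m(V)=1$.

On the other hand, $m_y(V)=0$ for every $y$. Indeed, the orbit map defining $m_y$ extends, near each point, to an analytic map on $\prod_i\SL_{r_i}(\C_\infty)$ whose image contains an open subset of $S(\C_\infty)$. The inverse image of $V$ thus lies locally in the zero set of a nonzero convergent power series, and the $F_\infty$-points of such a set have measure zero. So $m(V)=0$, a contradiction.

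Finally, let $S=Y(1)^2$. Only finitely many rank two modules have an endomorphism outside $A$ of bounded degree, since its trace and norm are bounded and each order has finitely many lattice classes. So the special points with bounded $\Delta$ lie on finitely many special curves, namely coordinate lines at CM values and curves $Y_0'(N)$. An irreducible curve with infinitely many CM points is therefore one of them. Conversely, every special curve contains infinitely many CM points.
\end{proof}

\end{document}
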